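# Schwartz's conjecture for complex hyperbolic $(p,q,r)$ triangle groups with $p\le 9$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $3\le p\le q\le r\le\infty$ with $p\le 9$. We prove that a complex hyperbolic $(p,q,r)$ triangle group is discrete and faithful if and only if $I_1I_3I_2I_3$ is not elliptic. This settles Schwartz's conjecture for all these triples. For $p\ge10$ we prove the conjectured criterion on an explicit range of the parameter. No computer calculation is used.

## 1. Introduction

Let $3\le p\le q\le r\le\infty$ with $r\ge4$, and let
$$\Gamma=\langle\sigma_1,\sigma_2,\sigma_3\mid\sigma_i^2=(\sigma_2\sigma_3)^p=(\sigma_3\sigma_1)^q=(\sigma_1\sigma_2)^r=1\rangle .$$
Put $(\theta_1,\theta_2,\theta_3)=(\pi/p,\pi/q,\pi/r)$, $c_i=\cos\theta_i$ and $x_i=\sin^2\theta_i$. The Hermitian form on $\mathbb C^{2,1}$ is linear in the first variable. The reflection in a positive vector $b$ is $R_bz=z-2\frac{\langle z,b\rangle}{\langle b,b\rangle}b$.

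A *complex hyperbolic $(p,q,r)$ triangle group* is a representation $\rho(\sigma_i)=I_i=R_{n_i}$, where $n_1,n_2,n_3$ is a basis of unit vectors with
$$|\langle n_j,n_k\rangle|=c_i\quad(\{i,j,k\}=\{1,2,3\}),\qquad \langle n_1,n_2\rangle\langle n_2,n_3\rangle\langle n_3,n_1\rangle=-c_1c_2c_3e^{i\alpha}.$$
Here $\alpha\in[-\pi,\pi]$, and $\alpha=0$ gives the real Fuchsian group. The Gram determinant is $-D$, where
$$D=c_1^2+c_2^2+c_3^2+2c_1c_2c_3\cos\alpha-1>0 .$$

**Conjecture** (Schwartz [S2]). *The representation $\rho:\Gamma\to\mathrm{PU}(2,1)$ is discrete and faithful if and only if neither $W_A=I_1I_3I_2I_3$ nor $W_B=I_1I_2I_3$ is elliptic.*

Both words have infinite order in $\Gamma$, so the condition is necessary. The problem is sufficiency.

### Previous results

The conjecture is known for the following triples.

* $(\infty,\infty,\infty)$: Goldman–Parker [GP] and Schwartz [S1], with a recent short proof by Gongopadhyay–Pratoussevitch [GoP].
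* $p$ sufficiently large, with no effective bound: Schwartz [S3].
* $(3,3,r)$: Parker–Wang–Xie [PWX] for finite $r$, and Parker–Will [PW] for $r=\infty$.
* $(3,q,\infty)$: Xu–Wang–Xie [XWX].
* $(4,4,\infty)$: Jiang–Wang–Xie [JWX].

The groups $(p,\infty,\infty)$ are studied by Xu–Zhang [XZ] and Quijas-Aceves [Q]. Ma–Xie [MX] treat $(4,4,r)$ at the parameter where $W_A$ is parabolic. Grossi [G] proved that $W_A$ becomes elliptic before $W_B$ when $p\le9$, and Liao–Parker [LP] refined this. These last two results concern the two words only and do not give discreteness.

### New results

The element $W_A$ is the product of the reflections in $n_1$ and $I_3n_2$. So it is non-elliptic exactly when
$$|\langle n_1,I_3n_2\rangle|^2=c_3^2+4c_1^2c_2^2+4c_1c_2c_3\cos\alpha\ \ge 1. \tag{1}$$

**Theorem A.** *Schwartz's conjecture holds whenever $p\le9$. More precisely, for these triples $\rho$ is discrete and faithful if and only if (1) holds.*

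For $p<\infty$ let $K=\langle\sigma_2,\sigma_3\rangle$. Let $o$ be a vector orthogonal to $n_2,n_3$ with $\langle o,o\rangle=-1$, and put
$$H=|\langle o,n_1\rangle|^2=D/x_1 .$$

**Theorem B.** *Let $p<\infty$ and $q\ge4$. Assume (1), and assume that $p\le9$ or $D\ge\frac16$. Then*
$$|\langle\rho(g)o,o\rangle|\ge1+2H\qquad\text{for all }g\in\Gamma\setminus K .$$
*In particular, $\rho$ is discrete and faithful.*

The last assertion follows from the inequality because $K$ is finite and embeds in $\mathrm{PU}(2,1)$. Theorem A follows from Theorem B when $q\ge4$. When $q=3$ it is the result of [PWX, PW].

If $p\ge10$ and $|\alpha|\le5\pi/6$, then $g=(c_1c_2c_3)^{1/3}>0.95$ and $D\ge3g^2-\sqrt3g^3-1>\frac16$. So Theorem B also proves the conjectured criterion on that range for every finite $p\ge10$. We do not treat the remaining range $p\ge10$, $D<\frac16$.

### Method

We start from the idea of Ma–Xie [MX]. They centre a Dirichlet domain at the fixed point of a dihedral vertex group and show that its local pattern of sides does not depend on the order of that group. We move the centre to the vertex of *smallest* order. We then prove four local statements that are independent of all three orders and of $\alpha$. A descending-link argument in the style of Bestvina–Brady [BB] replaces the Poincaré polyhedron theorem, so we never need the full combinatorics of the domain.

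## 2. Reduction to four local lemmas

Assume the hypotheses of Theorem B. Except at the end of §2.3, we take $q$ and $r$ finite.

### 2.1 Consequences of (1)

We have $0<x_3\le x_2\le x_1\le\frac34$ and $x_2\le\frac12$. Condition (1) is equivalent to
$$D\ge x_1+x_2-2x_1x_2-\tfrac12x_3. \tag{2}$$
The right side is nondecreasing in $x_1$. Hence
$$D\ge x_1+x_2(\tfrac12-2x_1)=\tfrac14+(x_1-\tfrac14)(1-2x_2),\qquad D\ge x_2(\tfrac32-2x_2). \tag{3}$$
So at least one of the following holds:

* **(I)** $p\le6$, $\ x_1\ge\frac14$ and $D\ge\frac14$.
* **(II)** $p\ge7$, $\ H\ge1$ and $D\ge\frac16$.
* **(III)** $p\in\{8,9\}$, $\ \frac19<x_1<\frac16$ and $H\ge1+x_2$.

In every case $D\ge\frac19$. Also, (1) gives $\cos\alpha\ge-c_1c_2/c_3\ge-c_1$.

Finally, for every permutation $(i,j,k)$ of $(1,2,3)$,
$$|\langle n_j,I_in_k\rangle|\ge1. \tag{4}$$
Indeed, for $\{i,j\}=\{1,2\}$, the number $|\langle n_j,I_in_3\rangle|^2$ exceeds the left side of (1) by $(c_3^2-c_i^2)(4c_j^2-1)\ge0$.

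### 2.2 Faces

Consider the usual triangulation of the real hyperbolic plane on which $\Gamma$ acts. Its vertices have types $1,2,3$, with angles $\theta_1,\theta_2,\theta_3$. The set of vertices of type 1 is $V=\Gamma/K$.

The points of $V$ adjacent to a given vertex of type 2 or 3 span a regular $q$-gon or $r$-gon. We call it the *face* centred at that vertex. The faces tile the plane, and we identify each face with its set of vertices.

To $gK\in V$ we attach the vector $\rho(g)o$, and we use the same letter for both. Distinct cosets are always regarded as distinct vertices.

Label the faces at $o$ cyclically as $F_j$, $j\in\mathbb Z/2p$, with $F_0=\langle\sigma_1,\sigma_2\rangle o$ and $F_1=\langle\sigma_1,\sigma_3\rangle o$. Write $F_j\cap F_{j+1}=\{o,v_j\}$. Then
$$v_0=\sigma_1o,\quad v_{-1}=\sigma_2v_0,\quad v_1=\sigma_3v_0,\qquad\sigma_2F_j=F_{-j},\quad\sigma_3F_j=F_{2-j}.$$
The vertices of $F_j$ other than $o,v_{j-1},v_j$ are called *diagonal*.

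Fix any negative vector $z$, and put $f(v)=|\langle z,v\rangle|^2$. Call a vertex $w\ne o$ *low* if $f(w)\le f(o)$.

**Lemma 1.** *The vertices $v_{j-1}$ and $v_{j+1}$ are not both low.*

**Lemma 2.** *If $w\in F_j$ and $w'\in F_{j+1}$ lie outside $\{o,v_j\}$, then*
$$\max(f(w),f(w'))>\min(f(o),f(v_j)).$$

**Lemma 3.** *Let $F\ne F'$ be faces at $o$ whose indices have the same parity. Suppose $w\in F$ and $w'\in F'$ are low. Then $\{F,F'\}=\{F_{j-1},F_{j+1}\}$ for some $j$, and $w$ or $w'$ belongs to $F_j$.*

**Lemma 4.** *If $j-j'$ is odd and $j-j'\not\equiv\pm1\pmod{2p}$, then $F_j$ and $F_{j'}$ do not both contain low vertices.*

Since $z$ is arbitrary, these statements hold at every vertex of $V$ by equivariance. They are proved in §§4–7.

### 2.3 Proof of Theorem B

Take $z=o$, and let $v_*\in V\setminus\{o\}$. Choose a compact convex union $P$ of triangles containing $o$ and $v_*$. For example, choose a triangle at each of these points, and intersect all half-planes that are bounded by reflection lines and contain both triangles.

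Let $\mathcal F$ be the set of faces with centres in $P$, and let $X$ be the set of their vertices. Join two points of $X$ if they lie in a common face of $\mathcal F$. This is a finite connected graph containing $o$ and $v_*$.

If two faces $F_{j-1},F_{j+1}$ at some vertex belong to $\mathcal F$, then so does $F_j$. Indeed, the triangles are acute, so the segment joining the two centres passes through the interior of a triangle that has the centre of $F_j$ as a vertex.

Order $X$ so that $f$ is nondecreasing. Since $f\ge1=f(o)$, we may put $o$ first.

*Claim. Any two neighbours $w,w'$ of a vertex $v$ that precede $v$ are joined by a path of vertices preceding $v$.*

Choose $F,F'\in\mathcal F$ with $v,w\in F$ and $v,w'\in F'$. If $F=F'$, there is nothing to prove.

Suppose $F$ and $F'$ share a side $vv'$. If $w$ or $w'$ equals $v'$, then $w$ and $w'$ lie in a common face of $\mathcal F$. Otherwise Lemma 2 gives $f(v')<f(v)$, and we use the path $w,v',w'$.

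In every other case, Lemmas 3 and 4 show that a single face lies between $F$ and $F'$, and that it contains $w$ or $w'$. This face belongs to $\mathcal F$, so the preceding case applies. The claim follows.

By the claim, deleting the last vertex of a connected initial segment of $X$ leaves it connected. So every initial segment is connected, and the second vertex $w$ shares a face with $o$.

If that face has $N$ sides, then $w$ is the image of $o$ under a reflection of the corresponding dihedral group. For some $1\le l<N$ this gives
$$|\langle w,o\rangle|=1+2H\,\frac{\sin^2(l\pi/N)}{\sin^2(\pi/N)}\ge1+2H .$$
As $f(v_*)\ge f(w)$, Theorem B follows for finite $q,r$.

Now allow $q$ or $r$ to be infinite, and fix a reduced word for $g\notin K$. It contains $\sigma_1$. By Tits's solution of the word problem, it stays reduced when the infinite orders are replaced by large finite ones, so it still represents an element outside $K$.

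The hypotheses on $\alpha$ are lower bounds on $\cos\alpha$, and they hold strictly at $\alpha=0$. Hence our Gram matrix is a limit of Gram matrices with finite orders that satisfy the hypotheses. Both sides of the required inequality are continuous in the Gram matrix, so it passes to the limit. ∎

## 3. Coordinates

Let $b$ be a positive vector and $\beta=\langle z,b\rangle$. If $\tau=\langle v,b\rangle/\langle b,b\rangle$ is real, then
$$f(R_bv)-f(v)=4\tau\big(\tau|\beta|^2-\operatorname{Re}(\bar\beta\langle z,v\rangle)\big). \tag{5}$$

Fix a permutation $(i,j,k)$. Put $\theta=\theta_k$, $\theta'=\theta_j$, $N=\pi/\theta$, $u=\tan^2\theta$ and $u'=\tan^2\theta'$. Multiply the $n$'s by unit scalars so that $\langle n_i,n_j\rangle=-\cos\theta$ and $\langle n_i,n_k\rangle=-\cos\theta'$. The vectors
$$m=n_i+n_j/\cos\theta,\qquad m'=n_i+n_k/\cos\theta'$$
are orthogonal to $n_i$ and have square norms $u$ and $u'$. Put
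$$\varepsilon=-\langle m',m\rangle,\qquad d=|\varepsilon|^2-uu'=D/(\cos\theta\cos\theta')^2 .$$

The *$(i;j,k)$-coordinates* of $z$ are $(y,t,t')=(\langle z,n_i\rangle,\langle z,m\rangle,\langle z,m'\rangle)$. Inverting the Gram matrix gives
$$\langle z,z\rangle=|y|^2-\frac{Q(t,t')}{d},\qquad Q(t,t')=u'|t|^2+u|t'|^2+2\operatorname{Re}(\varepsilon\,\bar t\,t'). \tag{6}$$

The reflections of $\langle I_i,I_j\rangle$ other than $I_i$ are the reflections $R_l$ in the vectors
$$m-\kappa_ln_i,\qquad\kappa_l=\tan\theta\cot l\theta,\qquad 1\le l\le N-1 .$$
The sequence $\kappa_l$ is decreasing, and
$$\kappa_1=1,\qquad\kappa_2=\tfrac12(1-u),\qquad\kappa_{N-l}=-\kappa_l,\qquad u+\kappa_l^2=u/\sin^2l\theta .$$
For $l=1,2,N-1$ the vectors are multiples of $n_j$, $I_jn_i$, $I_in_j$ respectively. Define $R'_l$ and $\kappa'_l$ in the same way from $m'$ and $\theta'$.

For real $\kappa,\kappa'$, the vectors $b=m-\kappa n_i$ and $b'=m'-\kappa'n_i$ satisfy
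$$|\langle b,b'\rangle|^2-\langle b,b\rangle\langle b',b'\rangle=d-Q(\kappa,\kappa').$$
So (4) gives $Q\le d$ at $(1,-1)$, $(\kappa_2,1)$ and $(1,\kappa_2')$. The function $Q$ is even, and it is convex in each variable separately. Hence
$$Q\le d\quad\text{on }\ \pm\big([-1,\kappa_2]\times\{1\}\big)\ \text{ and on }\ \pm\big(\{1\}\times[-1,\kappa'_2]\big). \tag{7}$$
One more use of convexity gives
$$Q(\kappa_l,\kappa'_{l'})\le d\quad\text{unless }(\kappa_l,\kappa'_{l'})=\pm(1,1). \tag{8}$$

**Lemma 5.** *Let $a_1,\dots,a_n\in\mathbb R^2$ and $\lambda_1,\dots,\lambda_n>0$ satisfy*
$$\sum_i\lambda_iQ(a_i)+\sum_{i<j}\lambda_i\lambda_j\det(a_i,a_j)^2\le d .$$
*Then $Q(\sum\xi_ia_i)\le d\sum|\xi_i|^2/\lambda_i$ for all $\xi_i\in\mathbb C$.*

*Proof.* Let $M$ have columns $\sqrt{\lambda_i}\,a_i$, and regard $Q$ as a Hermitian matrix of determinant $-d$. We must show that the eigenvalues of $M^TQM$ are at most $d$.

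The nonzero ones are those of the $2\times2$ matrix $QMM^T$. Its trace is the first sum above. By Cauchy–Binet, its determinant is $-d$ times the second sum. So its smaller eigenvalue is at most $0$, and by hypothesis its characteristic polynomial is nonnegative at $d>0$. Its larger eigenvalue is therefore at most $d$. ∎

## 4. Proof of Lemma 1

We may take $j=0$. Scale $z$ so that $z=o+\zeta$ with $\zeta\in o^\perp$ and $|\zeta|<1$. Then $f(o)=1$.

Put $A=1+2H$ and $E=A^2-1$. We have $v_{\pm1}=Ao+w_\pm$ with $w_\pm\in o^\perp$ and $|w_\pm|^2=E$. Also
$$\langle w_+,w_-\rangle=4H\big(H+\langle I_3n_1,I_2n_1\rangle\big)=E(1-2x_1)+16iHc_1c_2c_3\sin\alpha .$$

Let $G$ be the Gram matrix of $w_+,w_-$, and let $\Delta=\det G$. Put $\xi=H-1+2x_2$. By (2), $x_1\xi\ge x_2-\frac12x_3$, so $0<\xi\le H$. Substituting $2c_1c_2c_3\cos\alpha=D+x_1+x_2+x_3-2$, we find
$$\frac{\Delta}{64H^2}=x_1c_1^2(1+H)^2-(2c_1c_2c_3\sin\alpha)^2=x_1\xi^2-(x_2-x_3)(2x_1\xi-x_2+x_3)\le x_1\xi^2 .$$

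For $\lambda>0$, minimising over all $\zeta\in o^\perp$ gives
$$f(v_1)+f(v_{-1})+\lambda|\zeta|^2\ \ge\ \lambda A^2\,(1,1)(\lambda I+G)^{-1}(1,1)^T=\frac{2\lambda A^2(\lambda+2Ex_1)}{\lambda^2+2E\lambda+\Delta}.$$
If the right side is at least $2+\lambda$, then $f(v_1)+f(v_{-1})>2$ and we are done. That condition simplifies to
$$4E(x_1A^2-1)\ge\lambda^2+\Delta(1+2/\lambda).$$

Take $\lambda=2\xi$, use the bound on $\Delta$, and divide by $16H$. Writing $x=x_2$, we see that it suffices to prove
$$x_1\big[(12-16x)H^2+(5+8x-16x^2)H+1\big]\ \ge\ 1+H+\frac{\xi^2}{4H}. \tag{9}$$
The right side is at most $1+\frac54H$.

*Case (I).* The left side is at least $4DH+5D\ge H+1+D\ge1+\frac54H$.

*Case (II).* Here $x\le\frac14$, so the left side is at least
$$8DH+5D+\frac DH\ \ge\ \frac43H+\frac56+\frac1{6H}.$$
This exceeds $1+\frac54H$ because $H^2-2H+2>0$.

*Case (III).* Write $H=1+\eta$, so that $x\le\min(\eta,\frac16)$. The bracket in (9), minus $9(1+H)$, equals
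$$20\eta+12\eta^2-8x(1+2x)-8x(3+2x)\eta-16x\eta^2\ \ge\ 4\eta+9\eta^2 .$$
Also $\xi=\eta+2x\le\min(3\eta,\eta+\frac13)$. Therefore $\frac94\xi^2\le\frac94(\eta+3\eta^2)\le4\eta+9\eta^2$. Since $x_1>\frac19$ and $H\ge1$, this proves (9). ∎

## 5. Proof of Lemma 2

Take $j=0$ and use $(1;2,3)$-coordinates. Unprimed quantities belong to $F_0$ and primed ones to $F_1$. The argument is symmetric in the two faces.

Let $o_\sigma$ be the vector with coordinates $(\sigma,1,1)$. Then $o_1$ is a multiple of $o$, and $o_{-1}=I_1o_1$. Moreover $o_\sigma=o_0+\sigma n_1$ is negative for $|\sigma|\le1$. In particular $Q(1,1)>d\ge Q(1,-1)$, so $\operatorname{Re}\varepsilon>0$.

Expanding the square norm of $z-\omega o_\sigma$ and using (6), we get, for all $\omega\in\mathbb C$ and $|\sigma|\le1$,
$$Q(t-\omega,t'-\omega)>d\Big(|y-\sigma\omega|^2+2\operatorname{Re}(\bar\omega\langle z,o_\sigma\rangle)\Big). \tag{10}$$

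Suppose the lemma fails, so that $f(w)$ and $f(w')$ are both at most $\min(f(o),f(v_0))$. For some $1\le l\le N-2$ we have $w=R_{l+1}o=R_lv_0$. Put
$$k=\tfrac12(\kappa_l+\kappa_{l+1}),\qquad\mu=\tfrac12(\kappa_l-\kappa_{l+1}),\qquad\beta_\sigma=t-(k-\sigma\mu)y .$$
Then
$$2\mu=\frac{u\cos\theta}{\sin l\theta\,\sin(l+1)\theta}=\frac{u+\kappa_{l+1}^2}{1-\kappa_{l+1}}=\frac{u+\kappa_l^2}{1+\kappa_l}. \tag{11}$$
We have $\mu\le\frac14(1+u)\le\frac12$, $\ |k|\le1-\mu$ and $|k|\le\frac34$. By (5) and (11),
$$2\operatorname{Re}(\bar\beta_\sigma\langle z,o_\sigma\rangle)\ge|\beta_\sigma|^2/\mu\qquad(\sigma=\pm1). \tag{12}$$

Define $l',k',\mu',\beta'_\sigma$ from $w'$ in the same way. Applying $I_1$ to $z,w,w'$ replaces $(k,k')$ by $(-k,-k')$.

### Case 1: $kk'\le0$

We may assume $k\le0\le k'$ and $|k|\le k'$. Inequality (12) can be rewritten as
$$2\operatorname{Re}(\bar\beta_\sigma\langle z,o_0\rangle)\ge|\beta_0|^2/\mu-\mu|y|^2 .$$
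This is affine in $\sigma$, so it holds for all $\sigma\in[-1,1]$.

Put $\nu=\frac12(\mu+\mu')$, $\ \delta=\frac12(\beta_0-\beta'_0)$ and $\ell=(\ell_1,\ell_2)=(k-\sigma\nu,\ k'-\sigma\nu)$. Apply (10) to the vector $o_0$ with $\omega=\frac12(\beta_\sigma+\beta'_\sigma)$. By Cauchy–Schwarz,
$$Q\big(\delta\,(1,-1)+y\,\ell\big)>d\big(|\delta|^2/\nu+(1-\nu)|y|^2\big).$$
Since $Q(1,-1)\le d$, this contradicts Lemma 5 as soon as $\sigma$ is chosen so that
$$Q(\ell)+\nu(\ell_1+\ell_2)^2\le d(1-\nu)^2. \tag{13}$$

If $k+k'\le2\nu$, choose $\sigma=(k+k')/(2\nu)$. Then $\ell=\frac12(k'-k)(-1,1)$ and $\frac12(k'-k)\le1-\nu$. So (13) holds.

Otherwise choose $\sigma=1$, and put $\Sigma=\ell_1+\ell_2>0$. Then $-\ell_2<\ell_1<0$, so $Q(\ell)\le d\ell_2^2$ by (7). Also
$$(1-\nu)^2-\ell_2^2=(1-k')(1+k'-2\nu)\ge\tfrac14(1+\Sigma).$$
We have $2\nu\le\frac34-\Sigma$ and $\Sigma\le k'-\mu'\le\frac12$. Hence
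$$\nu\Sigma^2\le\tfrac12(\tfrac34-\Sigma)\Sigma^2\le\tfrac9{128}\Sigma\le\tfrac1{36}(1+\Sigma).$$
As $d\ge D\ge\frac19$, inequality (13) follows.

### Case 2: $kk'>0$

We may assume $k,k'>0$. Then $l+1\le N/2$, and likewise for $l'$. So $\kappa=\kappa_{l+1}$ and $\kappa'=\kappa'_{l'+1}$ are nonnegative.

If $l=l'=1$, then $w=v_{-1}$ and $w'=v_1$, contrary to Lemma 1. So we may assume $l\ge2$, and hence $N\ge6$. From (11), and because $\phi\cot\phi$ is decreasing on $(0,\pi)$,
$$\kappa\le\tfrac23\kappa_2\le\tfrac13,\qquad\mu\le\frac1{4\cos^2\theta\,(4\cos^2\theta-1)}\le\frac16,$$
$$\kappa'\le\tfrac12,\qquad\frac{\kappa'^2}{1-\kappa'}\le2\mu'\le1-\kappa'.$$

Apply (10) and (12) with $\sigma=1$ and $\omega=\beta_1+\beta_1'$. With $\eta=y-\omega$, this gives
$$Q\big(\eta\,(\kappa,\kappa')+\beta_1(\kappa,\kappa'-1)+\beta_1'(\kappa-1,\kappa')\big)>d\Big(|\eta|^2+\frac{|\beta_1|^2}{\mu}+\frac{|\beta'_1|^2}{\mu'}\Big).$$
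This contradicts Lemma 5 provided that
$$T+Lu+L'u'+2B\operatorname{Re}\varepsilon\le d, \tag{14}$$
where
$$\begin{aligned}
T&=\mu\kappa^2+\mu'\kappa'^2+\mu\mu'(1-\kappa-\kappa')^2,& L&=(1+\mu')\kappa'^2+\mu(1-\kappa')^2,\\
B&=\kappa\kappa'-\mu\kappa(1-\kappa')-\mu'\kappa'(1-\kappa),& L'&=(1+\mu)\kappa^2+\mu'(1-\kappa)^2 .
\end{aligned}$$
We bound these four quantities in turn.

* We have $12T\le2\kappa^2+(1-\kappa')\big(6\kappa'^2+(1-\kappa-\kappa')^2\big)$, and this bound is convex in $\kappa$. At $\kappa=0$ it equals $1-\kappa'(3-9\kappa'+7\kappa'^2)\le1$. At $\kappa=\frac13$ it equals $\frac23+\kappa'(\frac{25}3\kappa'-7\kappa'^2-\frac{16}9)\le\frac23+\frac{23}{72}<1$. So $T\le\frac1{12}$.

* We have $L\le\frac12\kappa'^2(3-\kappa')+\frac16(1-\kappa')^2$, which is convex on $[0,\frac12]$. So $L\le\frac{17}{48}<0.355$.

* By convexity in $\kappa$, we have $L'\le\max(\mu',\frac7{54}+\frac49\mu')\le\frac14(1+u')$.

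* Since $1-\kappa\ge2\kappa$, we have
$$B\le\kappa\kappa'(1-2\mu')\le\kappa\Big(\kappa'-\frac{\kappa'^3}{1-\kappa'}\Big)\le0.3\,\kappa .$$
The last step follows from $(\kappa'-0.4)^2(\kappa'+1.8)+0.012-0.02\kappa'\ge0$. Thus $B\le0.2\,\kappa_2$. Now $Q(\kappa_2,1)\le d$ gives $2B\operatorname{Re}\varepsilon\le0.2\,(d-u)$.

Put $U=\max(u,u')=\tan^2\theta_2\le1$. By these bounds, (14) follows from
$$0.8\,d\ \ge\ \tfrac1{12}+0.405\,U+0.25\,U^2. \tag{15}$$

If $p\ge10$, then $d\ge\frac16$ and $U<0.11$, so (15) holds.

If $p\le9$, replace $x_1$ by $\frac19$ in (2). The resulting lower bound for $d$ is nonincreasing in $x_3$, so
$$d\ge\frac{\frac19+\frac79x_2-\frac12x_3}{(1-x_2)(1-x_3)}\ge\frac{\frac19+\frac5{18}x_2}{(1-x_2)^2}=\frac19+\frac U2+\frac7{18}U^2 .$$
This implies (15), because $\frac{0.8}9-\frac1{12}=\frac1{180}>0.005\,U$. ∎

## 6. Proof of Lemma 3

This lemma plays the role that Phillips's theorem [Ph] plays in [MX].

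We treat $F=F_0$, using $(2;1,3)$-coordinates, so that $\theta'=\theta_1$. For $F=F_1$, interchange the indices 2 and 3. Write $s=\sin\theta$ and $c=\cos\theta$.

There is a reflection $\gamma=R'_{l'}$ with $F'=\gamma F$. Write $w=R_lo$ and $w'=\gamma R_{\tilde l}\,o$, and put $\kappa'=\kappa'_{l'}$.

Suppose the conclusion fails. The equality $(\kappa_l,\kappa')=(1,1)$ would mean $w=v_0$ and $F'=F_2$. The equality $(\kappa_l,\kappa')=(-1,-1)$ would mean $w=v_{-1}$ and $F'=F_{-2}$. So neither occurs, and (8) applies to $(\kappa_l,\kappa')$. For the same reason it applies to $(\kappa_{\tilde l},\kappa')$.

Let $e$ and $e'$ be the vectors with coordinates $(0,1,0)$ and $(0,0,1)$. Then $e$ is a multiple of $o$. Put $\beta=t-\kappa_ly$ and $\beta'=t'-\kappa'y$. Since $w$ is low, (5) gives
$$\operatorname{Re}(\bar\beta\langle z,e\rangle)\ge\frac{|\beta|^2}{u+\kappa_l^2}.$$
Define
$$\Phi(z)=\frac{|\beta'|^2}{u'+\kappa'^2}-\operatorname{Re}(\bar\beta'\langle z,e'\rangle).$$
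By (5), $\Phi(z)$ is a constant multiple of $f(\gamma e')-f(e')$. So $\Phi(\gamma z)=-\Phi(z)$.

The vector $z-\beta e-\beta'e'$ has coordinates $y\,(1,\kappa_l,\kappa')$. By (8), its square norm is nonnegative. Expanding this square norm and using $\langle z,z\rangle<0$, we obtain
$$2d\,\Phi(z)>Q(\beta,\beta')+\frac{2d\,|\beta|^2}{u+\kappa_l^2}+\frac{2d\,|\beta'|^2}{u'+\kappa'^2}.$$

Put $g_l=\sin^2(l\theta)/s^2\ge1$ and $g'=\sin^2(l'\theta_1)/x_1\ge1$. Minimising the right side over $\beta$ gives
$$2dc^2\,\Phi(z)>\Big(s^2+2Dg'-\frac{H+s^2}{1+2Hg_l}\Big)|\beta'|^2 .$$
The same inequality holds with $\gamma z$ and $\tilde l$ in place of $z$ and $l$, and $|\beta'|$ is unchanged. Adding the two yields
$$2s^2+4Dg'<(H+s^2)\Big(\frac1{1+2Hg_l}+\frac1{1+2Hg_{\tilde l}}\Big). \tag{16}$$

The right side is at most $1+2s^2$, so $Dg'<\frac14$. Hence $p\ge7$. If $2\le l'\le p-2$, then $g'\ge4c_1^2\ge3$ and $Dg'\ge\frac13$, which is impossible. So $\{F,F'\}=\{F_{j-1},F_{j+1}\}$ for some $j$. In particular, the lemma is now proved for all other pairs of faces.

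If neither $w$ nor $w'$ is diagonal, then they are $v_{j-2}\in F_{j-2}$ and $v_{j+1}\in F_{j+2}$. As $p\ge7$, this pair of faces has just been excluded.

So one of $g_l,g_{\tilde l}$ is at least $4c^2$. Since $H\ge1$ and $c^2\ge\frac34$, the right side of (16) is at most
$$\frac H{1+2H}+\frac H{1+8H}+s^2\Big(\frac1{8c^2}+\frac13+\frac17\Big)\ \le\ \min\Big(\frac58,\frac{4H}9\Big)+s^2\ \le\ 4D+s^2 .$$
The last step uses that $D\ge\frac16$ or $x_1\ge\frac19$. This contradicts (16). ∎

## 7. Proof of Lemma 4

Suppose both faces contain low vertices.

Assume first that $v_j$ is low. Apply Lemma 3 to $F_{j+1}$ and $F_{j'}$. It shows that $j'=j+3$ and that $v_{j+2}$ is low, contrary to Lemma 1. The same argument applies to $v_{j-1}$, $v_{j'}$ and $v_{j'-1}$. So all the low vertices of the two faces are diagonal.

Write $z=o+\zeta$ as in §4, and choose phases so that $\langle o,n_1\rangle>0$. Let $a_0$ be the unit vector orthogonal to $o$ and $n_2$ with $\langle a_0,n_1\rangle<0$. Define $a_1$ in the same way using $n_3$, and define all $a_j$ by $K$-equivariance.

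We show that $\zeta$ makes a small Euclidean angle with each of $a_j$ and $a_{j'}$, although these two vectors are far apart.

### Step 1: the angle between $\zeta$ and $a_j$

By symmetry, consider $F_0$, with the notation of §6. Put $S=\sqrt H/s$ and $C=\sqrt{1+S^2}$. The unit vector $\hat m=m\cot\theta$ equals $-So-Ca_0$. Put
$$T=\langle z,\hat m\rangle=S-C\langle\zeta,a_0\rangle .$$

Let $R_lo$ be a low diagonal vertex. Replacing $z$ by $I_2z$ if necessary, we may assume that $\kappa=\kappa_l\in[0,\frac12]$. Put $\beta=T-\kappa y\cot\theta$ and $\beta_*=T-y\cot\theta$. Since $R_lo$ is low and $R_1o$ is not, (5) gives
$$\operatorname{Re}\beta\le-Ss^2|\beta|^2/\nu,\qquad\operatorname{Re}\beta_*\ge-Ss^2|\beta_*|^2,\qquad\text{where }\nu=s^2+\kappa^2c^2\le1 .$$

Now $(1-\kappa)T=\beta-\kappa\beta_*$. Maximising over $\beta$ with $\beta-\beta_*$ fixed gives
$$\kappa|\beta_*|^2-\frac{|\beta|^2}\nu\le\frac{\kappa\,|\beta-\beta_*|^2}{1-\kappa\nu}.$$
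Also $|\beta-\beta_*|=(1-\kappa)|y|\cot\theta$ and $1-\kappa\nu\ge c^2(1-\kappa^3)$. Therefore
$$\operatorname{Re}T\le S\tau|y|^2,\qquad\tau=\frac\kappa{1+\kappa+\kappa^2}\le\frac27 .$$
Note that $\tau=0$ if $N=4$.

Define $\psi\in[0,\pi]$ by $\cos\psi=\operatorname{Re}\langle\zeta,a_0\rangle$. Then $|y|^2\le\sin^2\psi$, so $C\cos\psi\ge S(1-\tau\sin^2\psi)>0$. Squaring gives
$$(1-2\tau)\tan^2\psi\le s^2/H .$$
Since $|\zeta|<1$, the angle between $\zeta$ and $a_0$ is less than $\psi$.

By (3), $s^2/H\le x_1x_2/D\le x_1/(\frac32-2x_2)$. We obtain the following bounds.

* If $p\ge7$, then $x_2\le x_1<0.19$. So $\tan^2\psi\le\frac94x_1$ and $\psi\le\frac32\theta_1$.
* If $p=5$ or $6$, then $x_2\le x_1<0.346$. So $\tan^2\psi\le\frac73\cdot\frac{0.346}{0.808}<1$ and $\psi\le\pi/4$.
* If $p=3$ or $4$, then $H\ge\frac13$. So $\tan^2\psi\le\frac32$ when $N=4$, and $\tan^2\psi\le7s^2<3$ when $N\ge5$. Hence $\psi\le\pi/3$.

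Let $\Theta$ be the angle between $a_j$ and $a_{j'}$. By the triangle inequality,
$$\Theta<3\theta_1\ \ (p\ge7),\qquad\Theta<\pi/2\ \ (p=5,6),\qquad\Theta<2\pi/3\ \ (p=3,4). \tag{17}$$

### Step 2: computing $\Theta$

Choose the phases of $n_2,n_3$ so that $\langle n_2,n_3\rangle=-c_1$. Then $K$ acts in the standard way on their real span. In this plane, the unit vectors
$$e_0=\frac{n_3+c_1n_2}{\sin\theta_1},\qquad e_1=\frac{n_2+c_1n_3}{\sin\theta_1}$$
make the angle $\theta_1$. We have $a_0=\omega_0e_0$ and $a_1=\omega_1e_1$ with $|\omega_0|=|\omega_1|=1$. By equivariance,
$$\cos\Theta=\operatorname{Re}(\omega_0\bar\omega_1)\cos n\theta_1,$$
where $n$ is the distance from $j$ to $j'$ in $\mathbb Z/2p$. Thus $n$ is odd and $3\le n\le p$.

The number $\omega_0\bar\omega_1$ is a positive multiple of $\overline{\langle e_0,n_1\rangle}\,\langle e_1,n_1\rangle$, and hence of
$$Z+\frac{c_1(c_2-c_3)^2}{c_2c_3},\qquad Z=e^{-i\alpha}(1+c_1e^{i\alpha})^2 .$$
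By §2.1, $\operatorname{Re}Z-c_1|Z|=x_1(c_1+\cos\alpha)\ge0$. So $\operatorname{Re}(\omega_0\bar\omega_1)\ge c_1$.

It follows that $\cos\Theta\le\cos3\theta_1$ for $p\ge7$, that $\cos\Theta\le0$ for $p=5,6$, and that $\cos\Theta\le c_1\cos3\theta_1=-\frac12$ for $p=3,4$. Each of these contradicts (17). ∎

This completes the proofs of Theorems A and B.
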